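\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ph}{\widehat\Phi}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title{Einstein Metrics near Joyce's Spin(7)-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.}
Joyce \cite{J1} constructed compact 8-manifolds with holonomy $\Spin(7)$ by gluing two ALE spaces into orbifolds with singular points $\R^8/G$, where $G$ is the quaternion group. We prove the converse. Every closed spin Einstein manifold with Einstein constant at least $-1$ which is sufficiently Gromov--Hausdorff close to such an orbifold has holonomy in $\Spin(7)$, is obtained by gluing, and is determined by its periods and the choice of ALE spaces. No curvature bound is assumed. The main step is to classify the possible bubbles, singular ones included. In particular, Joyce's two spaces are the only ALE $\Spin(7)$-manifolds asymptotic to $\R^8/G$.

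\section{Introduction}\label{intro}

This paper describes the spin Einstein metrics near the orbifolds of Joyce's second construction of compact $\Spin(7)$-manifolds \cite{J1}, \cite[Chapter 15]{J2}. We first recall that construction.

Give $\R^8=\C^4$ the Euclidean metric $g_0$ and the $\Spin(7)$-form $\Phi_0=\frac12\omega_0^2+\operatorname{Re}(dz_1\wedge\dots\wedge dz_4)$. The maps
\[\alpha(z)=iz,\qquad \beta(z)=(\bar z_2,-\bar z_1,\bar z_4,-\bar z_3)\]
generate a quaternion group $G\subset\Spin(7)$ of order $8$, acting freely away from $0$. Put $\cC=\R^8/G$. Each $I\in\{\alpha,\beta,\alpha\beta\}$ is a complex structure on $\R^8$. The blow-up of $(\R^8,I)/\langle I\rangle$ carries Calabi's Ricci-flat metric \cite{Ca}, and its free quotient by $G/\langle I\rangle$ is an ALE manifold $X_I$ asymptotic to $\cC$. The three $X_I$ are one Riemannian manifold $X$, attached to $\cC$ in three ways. Joyce observed that $X_\alpha$ and $X_\beta$ carry torsion-free $\Spin(7)$-structures $\Phi_\alpha,\Phi_\beta$ asymptotic to $\Phi_0$.

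By a \emph{Joyce orbifold} we mean a compact connected orbifold $Z$ with a torsion-free $\Spin(7)$-structure $\Phi_Z$, whose singular set consists of $k\ge1$ points $p_1,\dots,p_k$, each with tangent cone $(\cC,\Phi_0)$. We fix these identifications and write $Z'$ for the regular part. Joyce finds such orbifolds as quotients of Calabi--Yau 4-orbifolds; Clancy \cite{Cl} gives more. Joyce replaces each $p_j$ by a small copy of $X_\alpha$ or $X_\beta$ and perturbs the result to a torsion-free structure.

This leaves open whether there are other local models, and whether there are other $\Spin(7)$-metrics, or other Einstein metrics, near $Z$. For the local models we prove the following analogue of Kronheimer's classification in dimension four \cite{Kr}. Here $tX$ denotes $X$ with distances multiplied by $t$.

\begin{thm}\label{ale}
A complete Ricci-flat spin $8$-manifold which has $\cC$ as a tangent cone at infinity is isometric to $tX$ for some $t>0$. Up to scale, the only ALE $\Spin(7)$-manifolds asymptotic to $(\cC,\Phi_0)$ are $(X_\alpha,\Phi_\alpha)$ and $(X_\beta,\Phi_\beta)$.
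\end{thm}

Our result on compact manifolds is, in short:

\begin{thm}\label{main}
For each Joyce orbifold $Z$ there exists $\ep>0$ with the following property. Let $(M,g)$ be a closed spin $8$-manifold with $\Ric=\Lambda g$, $\Lambda\ge-1$, and $d_{GH}(M,Z)<\ep$. Then $\Lambda=0$, the holonomy of $g$ lies in $\Spin(7)$, and $(M,g)$ is obtained from $Z$ by gluing.
\end{thm}

To make the last phrase precise we must allow unrelated scales at different points. For small $t\in(\R\setminus0)^k$ let $M_t$ be obtained by replacing $p_j$ by $|t_j|X_\alpha$ if $t_j>0$, and by $|t_j|X_\beta$ if $t_j<0$. With real coefficients,
\[H^4(M_t)=H^4(Z)\oplus\R e_1\oplus\dots\oplus\R e_k,\]
where $e_j$ is the class of $\Phi_\alpha$ or $\Phi_\beta$ on the $j$-th piece. Write $H^4(Z)=H\oplus P$, where $H=\R[\Phi_Z]\oplus H^4_-(Z)$ and $P$ is the orthogonal complement of $[\Phi_Z]$ in $H^4_+(Z)$. By the \emph{periods} of a closed 4-form on $M_t$ we mean its class modulo $P$.

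We write $(M_i,\Phi_i)\to(Z,\Phi_Z)$ if there are Gromov--Hausdorff approximations $f_i:Z\to M_i$, with errors tending to $0$, which on each compact subset of $Z'$ are eventually embeddings with $f_i^*\Phi_i\to\Phi_Z$ smoothly.

\begin{thm}\label{surj}
Let $(Z,\Phi_Z)$ be a Joyce orbifold.
\begin{itemize}
\item[\rm(i)] For every small $(h,t)\in H\times(\R\setminus0)^k$ there is a $\Spin(7)$-manifold $\cG(h,t)=(M_t,\Phi_{h,t})$ with periods $[\Phi_Z]+h+\sum t_j^4e_j$, such that $\cG(h,t)\to(Z,\Phi_Z)$ as $(h,t)\to0$.
\item[\rm(ii)] If closed $\Spin(7)$-manifolds $(M_i,\Phi_i)$ converge to $(Z,\Phi_Z)$, then $(M_i,\Phi_i)\cong\cG(h_i,t_i)$ for all large $i$, where $(h_i,t_i)\to0$.
\end{itemize}
\end{thm}

\begin{thm}\label{ein}
Let $(M_i,g_i)$ be closed spin Einstein $8$-manifolds with Einstein constants $\Lambda_i\ge-1$, converging to a Joyce orbifold $Z$ in the Gromov--Hausdorff sense. Then for large $i$ the metric $g_i$ is induced by a torsion-free $\Spin(7)$-structure $\Phi_i$. A subsequence of $(M_i,\Phi_i)$ converges to $(Z,\Phi')$, where $\Phi'$ is one of at most three forms which make the Riemannian orbifold $Z$ a Joyce orbifold.
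\end{thm}

These two theorems give Theorem \ref{main}, in the sense that $(M,g)$ is isometric to some $\cG(h,t)$ built from one of the forms $\Phi'$. In particular the metrics constructed in \cite{J1} at small scales belong to these families. We make no claim about non-spin manifolds or other groups $G$.

Near a \emph{smooth} $\Spin(7)$-metric the Ricci-flat deformations are understood by the work of Wang \cite{Wa}, Dai, Wang and Wei \cite{DWW} and Nordstr\"om \cite{No}. In dimension four, Ozuch \cite{Oz} shows that all Einstein metrics near an orbifold arise by gluing trees of Ricci-flat ALE orbifolds. Yao \cite{Ya} extends part of this to higher dimensions, assuming an $L^{n/2}$ curvature bound and a smooth bubble. We have no such bound, so a bubble could a priori have a singular set of dimension four. We therefore prove Theorem \ref{ale} for singular limit spaces too.

The proof extends parallel spinors inwards from infinity, as Witten \cite{Wi} and Nakajima \cite{Na} do, and then extends the Killing fields of $\cC$. Symmetries of the ends of smooth $G_2$-manifolds are extended by Karigiannis and Lotay \cite{KL} and by Foscolo, Haskins and Nordstr\"om \cite{FHN}. Imagi \cite{Im} classifies possibly singular special Lagrangian bubbles through the symmetry of their cone and deduces the surjectivity of a gluing map; we choose the centre of a blow-up as he does. Our treatment of necks follows Bando \cite{Ba} and Ozuch \cite{Oz}.

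In \S\ref{back} we collect background material. We extract bubbles in \S\ref{blow}, classify them in \S\ref{class}, and put the results together in \S\ref{comb}. Theorem \ref{surj} is proved in \S\S\ref{glue}--\ref{onto} and Theorem \ref{ein} in \S\ref{last}.

\section{Spin(7) Geometry and Convergence Theory}\label{back}

An estimate $T=O(r^\nu)$ in a chart on $\cC$ includes $\partial^lT=O(r^{\nu-l})$ for $l\le10$, and likewise for other weights. The letter $C$ denotes constants.

\subsection{Spin(7)-Structures}
The following facts may be found in \cite[Chapter 10]{J2} and \cite[\S2.1]{Le}. A 4-form $\Phi$ is \emph{admissible} if it is pointwise equivalent to $\Phi_0$. Such a form amounts to a metric, an orientation and a unit positive spinor up to sign. It is parallel if and only if it is closed. We have
\[\Lambda^4_+=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27},\qquad\Lambda^4_-=\Lambda^4_{35}.\]
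The infinitesimal action $A\mapsto A\diamond\Phi$ of $\mathfrak{gl}(8)$ has image $\Lambda^4_{1+7+35}$, and the symmetric part of $A$ is a linear function of $A\diamond\Phi$. The admissible forms near $\Phi$ are exactly
\begin{equation}\label{N}
\Phi+\zeta+N(\zeta),\qquad\zeta\in\Lambda^4_{1+7+35},
\end{equation}
where $N$ is a smooth map into $\Lambda^4_{27}$ with $N(0)=0$ and $dN(0)=0$. If $\Phi$ is parallel, there are parallel isomorphisms $S^-\cong T$ and $S^+\cong\Lambda^4_{1+7}$ under which the Dirac operator is
\begin{equation}\label{dirac}
DV=\pi_{1+7}(\cL_V\Phi).
\end{equation}

\subsection{The Group $G$ and the Space $X$}
Identify $\R^8$ with $\HH^2$ so that $G$ lies in the group $\Sp(1)$ of right scalar multiplications. The centralizer of $G$ in $\mathrm O(8)$ is $\Sp(2)\subset\SU(4)$. Spin structures on $S^7/G$ correspond to lifts of $G$ to $\Spin(8)$. Under $\Sp(2)\times\Sp(1)$ we have $S^+=\R^5\oplus\operatorname{Im}\HH$, each factor acting on its own summand. We call $\R\alpha,\R\beta,\R\alpha\beta\subset\operatorname{Im}\HH$ the \emph{axes}.

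\begin{lem}\label{alg}
\begin{itemize}
\item[\rm(i)] The fixed space in $S^+$ of a lift of $G$ is $\R^5$ or an axis. That of a subgroup of order $4$ has dimension $2$ or $6$.
\item[\rm(ii)] The spinor of $\Phi_0$ spans an axis. For the lift fixing it, $\langle\alpha\beta\rangle$ has a fixed space of dimension $6$.
\item[\rm(iii)] Isometries of $\cC$ preserve orientation. They permute the axes, and the spaces $X_I$, transitively.
\item[\rm(iv)] An $8$-manifold with five independent parallel positive spinors is flat.
\end{itemize}
\end{lem}
\begin{proof}
The lift through $\Sp(1)$ fixes $\R^5$ and acts on the axes by the three non-trivial characters of $G$. The other lifts are its twists by these characters. This gives (i). For the lift fixing $\R I$, the subgroup with six fixed spinors is $\langle I\rangle$.

The spinor of $\Phi_0$ is fixed by $\Sp(2)$ and by a lift of $G$, so it spans an axis. Each of $\alpha,\beta$ is the scalar $i$ in some $\SU(4)\subset\Spin(7)$ \cite[\S4]{J1}, and so fixes only two spinors. This gives (ii).

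All automorphisms of $G$ are conjugations in $\Sp(1)$. So the normalizer of $G$ lies in $\Sp(2)\Sp(1)$ and induces all of them, which gives (iii).

In (iv) the holonomy algebra is conjugate into $\mathfrak{sp}(1)$. Thus $\Rm=\sum c_{ab}\,\omega_a\otimes\omega_b$ with $c$ symmetric, where $\omega_1,\omega_2,\omega_3$ are the K\"ahler forms of $\HH^2$. The six forms $\omega_a\wedge\omega_b$ are independent, so the Bianchi identity gives $c=0$.
\end{proof}

Let $\vartheta$ be the contact form of $S^7$ and $g_{FS}$ the quotient metric on $\C P^3$. The double cover of $tX$ is $\mathcal O_{\C P^3}(-4)$ with the metric
\begin{equation}\label{calabi}
\frac{dr^2}{1-t^8r^{-8}}+r^2(1-t^8r^{-8})\vartheta^2+r^2g_{FS},\qquad r\ge t .
\end{equation}
In this chart $\Phi_I-\Phi_0=O(r^{-8})$ for $I=\alpha,\beta$. The covering involution changes the sign of the hyperplane class, so $H^p(X)=0$ for $p\ne0,4$ and $H^4(X)=\R$. The intersection form is negative, because $\C P^2\subset\mathcal O(-4)$ has self-intersection $-4$.

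\begin{lem}\label{van}
\begin{itemize}
\item[\rm(i)] Let $\xi$ be a $p$-form on $X$ with $\Delta\xi=0$ which tends to $0$ at infinity. If $p=1$ or $3$, or if $p=4$ and $\xi$ is exact, then $\xi=0$.
\item[\rm(ii)] On an ALE end of order $\tau>0$ whose group contains $-1$, a Killing field $V$ with $|V|/r+|\nabla V|\to0$ is zero.
\end{itemize}
\end{lem}
\begin{proof}
(i) The Bochner formula and the maximum principle on the end give $\xi=O(r^{-5})$. Integration by parts shows that $\xi$ is closed and coclosed, so it is exact in all cases. Integration along rays gives a primitive $O(r^{-4})$ on the end. This extends to a global primitive, as $S^7/G$ is a real homology sphere. Stokes' theorem now gives $\|\xi\|_{L^2}=0$.

(ii) The lift of $V$ to $\R^8$ is odd, so $\sup|V|\le Cr\sup|\nabla V|$ on each large sphere. Let $m(r)$ be the supremum of $|\nabla V|$ outside radius $r$. Integrating $\nabla^2V=\Rm*V$ from infinity gives $m(r)\le Cr^{-\tau}m(r)$. Hence $V$ vanishes far out, and so everywhere.
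\end{proof}

\subsection{Limits of Einstein Manifolds}
By a \emph{limit space} we mean a non-collapsed pointed Gromov--Hausdorff limit $Y$ of complete Einstein 8-manifolds with bounded Einstein constants. We call it \emph{Ricci-flat} if the constants tend to $0$. We use the following results of Anderson \cite{An}, Cheeger and Colding \cite{CC}, Cheeger and Naber \cite{CN}, and Jiang and Naber \cite{JN}.
\begin{itemize}
\item[(L1)] A limit of dimension $8$ is non-collapsed. We have $Y=R\sqcup\Sigma$, where $R$ is an open connected Einstein manifold on which the convergence is smooth. Within any bounded set, the $\delta$-neighbourhood $T_\delta\Sigma$ has volume at most $C\delta^4$.
\item[(L2)] If $B\subset Y$ is closed and has zero $7$-dimensional Hausdorff measure, then each point outside $B$ is joined to almost every point by a minimal geodesic avoiding $B$. In particular $Y$ is the metric completion of $R$.
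\item[(L3)] If $Y$ is Ricci-flat, then $r^{-8}\vol B_r(y)$ is non-increasing. If it is constant, $Y$ is a cone with vertex $y$. Tangent cones at points are cones and Ricci-flat limit spaces. So are those at infinity when the volume growth is Euclidean.
\end{itemize}
We also use the refined Kato inequalities \cite{BKN,CGH}
\begin{equation}\label{kato}
|\nabla|\Rm||^2\le\tfrac79|\nabla\Rm|^2,\qquad|\nabla|\sigma||^2\le\tfrac78|\nabla\sigma|^2
\end{equation}
for a Ricci-flat 8-manifold and a spinor with $D\sigma=0$. On functions, $\Delta=\operatorname{div}\nabla$.

\section{Necks and Blowing-up}\label{blow}

\subsection{Coordinates on Necks}
Let $o$ be the vertex of $\cC$. Call $(y,r)$ \emph{$\delta$-conical} if the pointed Gromov--Hausdorff distance between $B_r(y)$ and $B_r(o)$ is at most $\delta r$.

\begin{lem}\label{iso}
There is $\delta_0>0$ such that a Ricci-flat limit space which is a cone with vertex $y$, with $(y,1)$ $\delta_0$-conical, is isometric to $\cC$.
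\end{lem}
\begin{proof}
If such cones converge to $\cC$, their links converge smoothly to $S^7/G$ by (L1). Eventually the links are Einstein with positive curvature operator, so they have constant curvature \cite{Ta}. Finally, $G$ has only one free orthogonal action on $S^7$ up to conjugacy.
\end{proof}

We shall often join charts in the following way. Suppose that two charts on overlapping annuli of $\cC$, at unit scale, nearly agree on $r$ and both pull a metric back to $g_0+O(\ep)$. The transition map has second derivatives $O(\ep)$, so its lift to $\R^8$ is within $O(\ep)$ of a rigid motion. The lift is equivariant for an automorphism of $G$. By averaging and polar decomposition we may therefore take the motion to be an isometry of $\cC$. We compose one chart with this isometry and interpolate, obtaining a single chart with error $O(\ep)$. We call this \emph{matching}.

Put $\tau=6.3$.

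\begin{lem}\label{neck}
For every small $\ep>0$ there is $\delta>0$ as follows. Let $Y$ be a limit space with Einstein constant $\Lambda$. Let $0<10r_1<r_2\le\infty$, where $|\Lambda|r_2^2\le1$, and suppose that $(y,r)$ is $\delta$-conical for $r_1\le r\le10r_2$.
\begin{itemize}
\item[\rm(i)] There is a chart from $\{r_1<r<r_2\}\subset\cC$ into $R$ in which $g-g_0=O(\ep)$ and $|d(y,\cdot)/r-1|\le C\ep$.
\item[\rm(ii)] If $\Lambda=0$, it can be chosen with $g-g_0=O\bigl(\ep(r_1/r)^\tau+\ep r/r_2\bigr)$.
\end{itemize}
\end{lem}
\begin{proof}
By (L1) there is such a chart on each dyadic annulus. Matching them one after another proves (i), even on a slightly larger annulus.

For (ii), the Bochner formula and \eqref{kato} show that $u=|\Rm|^{5/7}$ satisfies $\Delta u\ge-C\ep r^{-2}u$ weakly. For fixed $0<p<6$ and small $\ep$, the function $r^{-p}$ is a positive supersolution. Comparison with $p=5(\tau+2)/7<6$ and $p=5/7$ gives
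\begin{equation}\label{curv}
r^2|\Rm|\le C\ep\bigl((r_1/r)^\tau+r/r_2\bigr).
\end{equation}
For $r_2=\infty$ we apply this on finite annuli and pass to the limit.

Rescale a dyadic annulus to unit size, and let $\ep'$ be the right side of \eqref{curv} there. By interior estimates the derivatives of $\Rm$ are $O(\ep')$ too. The universal cover of the annulus is simply connected. Hence radial-gauge coframes on finitely many small balls can be patched to a coframe $e$, close to $dx$, with $\nabla e=O(\ep')$. Average $e$ to make it $G$-equivariant. Its Gram matrix is constant up to $O(\ep')$, so a constant matrix commuting with $G$ makes it orthonormal up to $O(\ep')$. Since $de=O(\ep')$, there is an equivariant map $x'$, close to $x$, with $dx'=e+O(\ep')$. This is a chart with error $O(\ep')$. Matching the new charts proves (ii).
\end{proof}

\subsection{Extraction of a Bubble}
\begin{prop}\label{bubble}
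Let $(M_i,g_i)$ be closed Einstein $8$-manifolds with $\Lambda_i\ge-1$ converging to $Z$. Then $\Lambda_i\to0$. For each $j$, after passing to a subsequence, there are $x_i\to p_j$ and $s_i\to0$ such that:
\begin{itemize}
\item[\rm(i)] $(M_i,s_i^{-2}g_i,x_i)$ converges to a Ricci-flat limit space $Y$ which has tangent cone $\cC$ at infinity and is not isometric to $\cC$;
\item[\rm(ii)] $(M_i,r_i^{-2}g_i,x_i)\to(\cC,o)$ whenever $r_i\to0$ and $r_i/s_i\to\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Myers' theorem bounds $\Lambda_i$ above, and (L1) gives $\Lambda_i\to0$. Let $\delta=\delta_0/2$. Take $r_0$ small, so that $(p_j,r)$ is $\delta/2$-conical for $r\le r_0$. For $x\in M_i$ let $s(x)$ be the infimum of those $s\le r_0$ for which $(x,r)$ is $\delta$-conical whenever $s<r\le r_0$. As $M_i$ is smooth and compact, $\inf s>0$.

In a fixed small ball about a point approximating $p_j$, choose $x_i$ with $s_i=s(x_i)$ at most twice the infimum of $s$ on that ball. Then $s_i\to0$. Any limit of the $x_i$ is therefore singular, so $x_i\to p_j$.

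In a limit as in (ii), every ball about the base point is $\delta$-conical. By Lemma \ref{iso} the tangent cones at that point and at infinity are $\cC$. The volume ratio is then constant, and (ii) follows from (L3). Likewise the tangent cone of $Y$ at infinity is $\cC$.

Suppose that $Y\cong\cC$, and take $x_i'$ converging to its vertex. Since $s(x_i')\ge s_i/2$, there is $r_i\in[s_i/4,r_0]$ such that $(x_i',r_i)$ is not $\delta$-conical. Pass to a subsequence. If $r_i/s_i$ is bounded, this contradicts $Y\cong\cC$. If $r_i$ is bounded below, it contradicts the choice of $r_0$. Otherwise it contradicts (ii), because $d(x_i,x_i')\le Cs_i$.
\end{proof}

\section{Classification of Bubbles}\label{class}

\begin{thm}[Singular version of Theorem \ref{ale}]\label{classif}
Let $Y$ be a Ricci-flat limit space of spin manifolds, with $\cC$ as a tangent cone at infinity. Then $Y$ is isometric to $\cC$ or to $tX$ for some $t>0$.
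\end{thm}

We shall solve the Dirac equation on the regular part $R$. This yields first parallel spinors and then Killing fields. The Killing fields integrate to an action of $\Sp(2)$ of cohomogeneity one, which determines $Y$.

The tangent cones at infinity form a connected set, so by Lemma \ref{iso} they all equal $\cC$. By Lemma \ref{neck}, $\Sigma$ is compact and $Y$ has an end on which $g-g_0=O(r^{-\tau})$. The manifold $R$ is spin, since $w_1$ and $w_2$ vanish on its compact subsets. Fix a spin structure.

\subsection{Spinors and Killing Fields}
In this subsection $R'$ is a finite connected cover of $R$ which is connected over the end, with group $G'\subset G$ at infinity. Let $\cH$ be the completion of the compactly supported smooth spinors on $R'$ in the norm $\|\nabla s\|_{L^2}$. Hardy's inequality gives $\|s/r\|_{L^2}\le C\|\nabla s\|_{L^2}$ on the end. As $R'$ is connected, it follows that $\cH\subset W^{1,2}_{\rm loc}$.

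\begin{lem}\label{solve}
The operator $D:\cH\to L^2$ is an isomorphism.
\end{lem}
\begin{proof}
It is isometric by the Lichnerowicz formula. So we need only show that $\sigma\in L^2$ and $D\sigma=0$ imply $\sigma=0$. By \eqref{kato},
\[|\sigma|\Delta|\sigma|\ge\tfrac17|\nabla|\sigma||^2 .\]
Thus $|\sigma|^{6/7}$ is subharmonic. It tends to $0$ at infinity by interior estimates, so it is at most $C_pr^{-p}$ for every $p<6$. Hence $|\sigma|=o(r^{-6})$.

The displayed inequality also holds for $(|\sigma|^2+\ep^2)^{1/2}$. Divide by this function, integrate against $\chi^2$ and let $\ep\to0$. For Lipschitz $\chi$ of compact support in $R'$ we get
\[\int\chi^2\bigl|\nabla|\sigma|^{1/2}\bigr|^2\le C\int|\nabla\chi|^2|\sigma|.\]
Let $\chi$ cut off between distances $\delta$ and $2\delta$ from $\Sigma$, and between radii $L$ and $2L$. Near $\Sigma$, (L1) bounds $\|\nabla\chi\|_{L^4}$. That region therefore contributes at most $C\|\sigma\|_{L^2(T_{2\delta}\Sigma)}$, which tends to $0$ with $\delta$. The outer region contributes $L^6o(L^{-6})$. So $|\sigma|$ is constant, and hence zero.
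\end{proof}

\begin{lem}\label{par}
Each $G'$-invariant $\psi_0\in S^+$ is the limit of a parallel spinor $\psi=\psi_0+O(r^{-\tau})$ on $R'$.
\end{lem}
\begin{proof}
Let $s_0$ be supported in the end and equal to $\psi_0$ far out. Then $\nabla s_0=O(r^{-\tau-1})$. By Lemma \ref{solve} there is $\psi\in s_0+\cH$ with $D\psi=0$. On spinors with $L^2$ gradient consider
\[Q(s,s')=\int\langle\nabla s,\nabla s'\rangle-\langle Ds,Ds'\rangle .\]
This vanishes if either argument lies in $\cH$. Hence $\|\nabla\psi\|^2=Q(\psi,\psi)=Q(s_0,s_0)$. The last quantity is a limit of boundary integrals of size $r^{6-\tau}$, so it is zero. Now $\partial(\psi-\psi_0)=O(r^{-\tau-1})$ and $(\psi-\psi_0)/r\in L^2$ on the end, which gives the rate.
\end{proof}

\begin{lem}\label{kill}
Let $A\in\mathfrak{so}(8)$ commute with $G'$ and annihilate a non-zero $G'$-invariant element of $S^+$. Then $R'$ has a Killing field $V_A=Ax+O(r^{-3})$, which is bounded over bounded subsets of $Y$.
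\end{lem}
\begin{proof}
Lemma \ref{par} gives a parallel admissible form $\Phi=\Phi_\infty+O(r^{-\tau})$, where $\Phi_\infty$ is constant and $A$-invariant. Let $V_0$ be supported in the end and equal to $Ax$ far out. There
\[\cL_{V_0}\Phi=d\mu,\qquad\mu=\iota_{Ax}(\Phi-\Phi_\infty)=O(r^{1-\tau}).\]
In particular $\cL_{V_0}\Phi\in L^2$. By \eqref{dirac} and Lemma \ref{solve} there is $V\in V_0+\cH$ with $\pi_{1+7}\cL_V\Phi=0$. As $\cL_V\Phi=\nabla V\diamond\Phi$, this form is anti-self-dual.

If $W\in\cH$, then $\cL_W\Phi$ is an $L^2$ limit of differentials of compactly supported forms. So its wedge product with any closed $L^2$ 4-form has integral zero. Since $\iota_{Ax}\Phi_\infty$ is closed, we obtain
\[-\|\cL_V\Phi\|^2_{L^2}=\int\cL_{V_0}\Phi\wedge\cL_{V_0}\Phi
=\lim_{L\to\infty}\int_{r=L}\iota_{Ax}\Phi\wedge d\mu
=\lim_{L\to\infty}\int_{r=L}\mu\wedge d\mu=0 .\]
Thus $V$ preserves $\Phi$ and is Killing. Interior estimates and $(V-V_0)/r\in L^2$ give $V-V_0=O(r^{-3})$.

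Finally let $U$ be the part of $R'$ inside a sphere of the end, chosen so that $V_0=0$ on $U$. Let $m>\sup_{\partial U}|V|$. As $V-V_0\in\cH$, the gradient of $(|V|-m)_+$ is a weak $L^2(U)$ limit of gradients of non-negative functions with compact support in $U$. The function $|V|$ is subharmonic by Bochner's formula. Testing it against these functions gives $\nabla(|V|-m)_+=0$, so $|V|\le m$ on $U$.
\end{proof}

\subsection{The Action of $\Sp(2)$}
Take $R'=R$. By Lemma \ref{alg}(i) the space of invariant positive spinors has odd dimension. Every $A\in\mathfrak{sp}(2)$ acts on it skew-symmetrically and so has a kernel. Hence $V_A$ exists for all $A\in\mathfrak{sp}(2)$. By Lemma \ref{van}(ii) it is linear in $A$, and the $V_A$ have the same brackets as the fields $Ax$.

\begin{lem}
Each $V_A$ is complete on $R$.
\end{lem}
\begin{proof}
Let $\phi_s$ be the local flow. Let $B$ consist of $\Sigma$ and the points whose trajectories do not exist for all $|s|\le1$. It is compact, since $V_A$ has linear growth. Let $E_\delta\subset R$ be the set of points whose trajectories meet $T_\delta\Sigma$ at some time $|s|\le1$. Such a trajectory either starts in $T_{2\delta}\Sigma$ or spends time at least $\delta/C$ there. The flow preserves volume, so
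\[\vol E_\delta\le C\delta^{-1}\vol T_{2\delta}\Sigma\le C\delta^3 .\]

We claim that $R\cap T_\delta B\subset E_\delta$. Let $x'\in R$ be at distance less than $\delta$ from $x\in B$. We may suppose $x\in R$. By (L2), join $x'$ to $x$ by a path in $R$ of length less than $\delta$. The flow preserves the length of this path until it ceases to exist on it, and at that time the path approaches $\Sigma$. So $x'\in E_\delta$.

It follows that $B$ has dimension at most $5$. By (L2), for $|s|\le1$ the map $\phi_s$ is $1$-Lipschitz on $Y\setminus B$, and so extends to $Y$. The extensions of $\phi_s$ and $\phi_{-s}$ are inverse almost everywhere, hence everywhere. They are therefore isometries, and preserve $\Sigma$. Thus trajectories stay at constant distance from $\Sigma$.
\end{proof}

Consequently $\Sp(2)$ acts isometrically on $R$. After rescaling, the action on distant annuli converges to the linear one. A distant orbit is thus a compact embedded hypersurface transverse to the rays, and so is a graph over $S^7/G$. Hence $R/\Sp(2)$ is a non-compact connected 1-manifold: an open interval or a closed half-line.

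\subsection{Proof of Theorems \ref{classif} and \ref{ale}}
Suppose first that $R/\Sp(2)$ is an open interval. The universal cover $R'$ is then $S^7\times\R$, with $G'=1$. By Lemmas \ref{par} and \ref{alg}(iv) it is flat. Its developing map is equivariant and sends orbits to concentric spheres. Hence $R=\{r>r_*\}\subset\cC$ for some $r_*\ge0$. If $r_*>0$, then $\Sigma$ has dimension $7$ by (L2), contrary to (L1). So $Y=\cC$.

Suppose next that $R/\Sp(2)$ is a half-line. Then the region inside a distant orbit is compact, so $Y=R$ is smooth. Let $K_1\subset K$ be the principal and non-principal isotropy groups. Then $Y$ is a vector bundle over $\Sp(2)/K$, and $K/K_1$ is a sphere. Since $\Sp(2)/K_1\cong S^7/G$, we have up to conjugacy $K_1=\Sp(1)\times G\subset\Sp(1)\times\Sp(1)$.

If $K/K_1=S^0$, then $Y$ has a double cover with two ALE ends, contrary to the Cheeger--Gromoll splitting theorem. Otherwise $K=K^0K_1$, where the identity component $K^0$ is $\Sp(2)$, $\Sp(1)^2$ or $\Sp(1)\times\mathrm U(1)$. In the first two cases $K/K_1$ is $S^7/G$ or $S^3/G$, which is not a sphere. In the last case $G$ normalizes $\mathrm U(1)$ and so meets it in a group of order $4$. Therefore $\pi_1(Y)=K/K^0=\mathbb Z_2$, and the universal cover $Y'$ has group $G'=\langle I\rangle$ at infinity, for some complex structure $I\in G$.

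The manifold $Y'$ is not flat, since it is not $\R^8$. By Lemmas \ref{par} and \ref{alg} it has exactly two parallel positive spinors. They define a parallel $\SU(4)$-structure $(\omega,\Omega)$, with $I\in\SU(4)$ at infinity. The eigenvalues of $I$ cannot be $(i,i,-i,-i)$, for then it would fix six spinors. So $I$ is scalar.

Lemma \ref{kill} now applies on $Y'$ to all of $\mathfrak{su}(4)$. We get an action of $\SU(4)$ with principal orbit $S^7/\mathbb Z_4$. It acts trivially on the plane of parallel spinors, and so preserves $\omega$ and $\Omega$. On the principal orbits, up to complex conjugation,
\begin{gather*}
g=ds^2+a^2\vartheta^2+b^2g_{FS},\qquad\omega=a\,ds\wedge\vartheta+\tfrac12b^2d\vartheta,\\
\Omega=e^{i\gamma}b^3(ds+ia\vartheta)\wedge\varpi .
\end{gather*}
Here $a,b,\gamma$ are functions of $s$, and $\varpi$ is the standard complex 3-form on $S^7$, with $d\varpi=4i\vartheta\wedge\varpi$. The equations $d\omega=d\Omega=0$ give $a=bb'$, $\gamma'=0$ and $(ab^3)'=4b^3$. Hence $(b')^2=1-cb^{-8}$ for a constant $c$.

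As $Y'$ is simply connected, the non-principal orbit has lower dimension. There the orbit volume tends to $0$ while $a$ stays bounded. This excludes $c<0$, and $c=0$ gives the singular cone. So $c=t^8>0$ and $Y'$ is \eqref{calabi}.

The covering involution is an isometry of \eqref{calabi}, so it is induced by a linear isometry of $\R^8$ normalizing $\langle I\rangle$. Together with $I$ this map generates a quaternion group. It is therefore a quaternionic structure on $\C^4$, which is unique up to $\mathrm U(4)$. Thus $Y=tX$, proving Theorem \ref{classif}.\qed

\begin{cor}\label{two}
If $X_I$ carries a parallel admissible form asymptotic to $\Phi_0$, then $I\in\{\alpha,\beta\}$ and the form is $\Phi_I$.
\end{cor}
\begin{proof}
For $I=\alpha\beta$ the double cover would be flat, by Lemmas \ref{alg}(ii), \ref{par} and \ref{alg}(iv). A parallel form is determined by its limit.
\end{proof}

Two ALE charts of $X$ differ asymptotically by an isometry of $\cC$. So Theorem \ref{ale} follows from Theorem \ref{classif}, Lemma \ref{alg}(iii) and Corollary \ref{two}.

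\section{Consequences of \S\S\ref{blow}--\ref{class} for Compact Manifolds}\label{comb}

We first describe the approximate solutions on $M_t$. In normal coordinates at $p_j$ we have $\Phi_Z=\Phi_0+d\mu_j$ with $\mu_j=O(r^3)$. On the end of the $j$-th rescaled ALE space the form is $\Phi_0+d\mu_j'$ with $\mu_j'=O(t_j^8r^{-7})$. Interpolating between $\mu_j'$ and $\mu_j$ on $|t_j|^{1/2}\le r\le2|t_j|^{1/2}$ gives a closed form $\Phi_t$, of class $[\Phi_Z]+\sum t_j^4e_j$.

This form is admissible outside the interpolation annuli, and on them it is $\Phi_0+O(|t_j|)$. Projecting it there to the admissible forms gives an admissible form $\Ph$, with metric $g_t$. Unless stated otherwise, derivatives and type decompositions on $M_t$ refer to $\Ph$.

By the $j$-th \emph{neck} we mean $\{L_0|t_j|\le r\le1/L_0\}$, with $L_0$ large and fixed. Let $\rho$ equal $r$ on the necks, and be comparable to $|t_j|$ inside the $j$-th neck and to $1$ outside all of them. Put
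\[w=\rho^{1/2}+(|t_j|/\rho)^{1/2}\]
near $p_j$, and extend $w$ to be comparable to $1$ elsewhere. Then
\begin{equation}\label{dini}
\int_{L|t_j|}^{1/L}w\,\frac{d\rho}{\rho}\le4L^{-1/2}.
\end{equation}
Let $|T|_{l,x}$ be the scale-invariant $C^{l,1/2}$ norm of $T$ on a ball about $x$ whose radius is a small fixed multiple of $\rho(x)$. Define
\[\|T\|_l=\sup|T|+\sup_x\frac{\rho(x)}{w(x)}|\nabla T|_{l,x},\qquad\|T\|=\|T\|_0 .\]
Products are bounded in these norms, uniformly in $t$. On the necks $g_t-g_0=O(w^2)$, so there we may replace $\nabla$ by $\partial$. The tensors $\Phi_t-\Ph$ and $\rho\nabla\Ph$ vanish outside the interpolation annuli and are $O(|t|^{3/4}w)$.

\begin{thm}\label{structure}
Let $(M_i,g_i)$ be as in Theorem \ref{ein}. After passing to a subsequence, the following hold.
\begin{itemize}
\item[\rm(I)] There are scales $s_{ij}\to0$ at which $M_i$ converges smoothly to $X$ near $p_j$. The manifold $M_i$ is diffeomorphic to $Z$ with each $p_j$ replaced by some $X_I$. On $\{Ls_{ij}\le r\le1/L\}$ the metric is as close to $g_0$ as we wish once $L$, and then $i$, are large.
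\item[\rm(II)] Suppose that $g_i$ is induced by a torsion-free $\Phi_i$, with $(M_i,\Phi_i)\to(Z,\Phi_Z)$. Then there are $(h_i,t_i)\to0$ and diffeomorphisms $F_i:M_{t_i}\to M_i$ such that $\|F_i^*\Phi_i-\Ph\|_3\to0$ and $F_i^*\Phi_i$ has periods $[\Phi_Z]+h_i+\sum_jt_{ij}^4e_j$.
\end{itemize}
\end{thm}
\begin{proof}
By Proposition \ref{bubble} and Theorem \ref{classif}, the bubble at $p_j$ is $X$ after we multiply its scale by a constant. We have three kinds of charts: embeddings of compact parts of $Z'$, embeddings of compact parts of $X$, and neck charts. The last come from Lemma \ref{neck}, which applies by Proposition \ref{bubble}(ii).

Choose $L_i\to\infty$ so slowly that $L_i^3s_{ij}\to0$ and the first two kinds have error $O(L_i^{-1})$ on $\{r\ge1/(4L_i)\}$ and on $\{r\le4L_is_{ij}\}$. Match the neck chart to the first at radius $1/L_i$. Then match the second to the neck chart at radius $L_is_{ij}$. The isometry of $\cC$ used in this last step turns $X$ into some $X_I$. This proves (I).

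In (II) we also require $f_i^*\Phi_i-\Phi_Z=O(L_i^{-1})$ in the first chart. Apply Lemma \ref{neck}(ii) with $r_1/s_{ij}$ and $r_2$ fixed. The neck chart then has error $O(w^2)$, where $w$ is defined with $|t_{ij}|=s_{ij}$. Between the two matching radii $w^2\le CL_i^{-1}$, and elsewhere $w^2\ge L_i^{-1}/C$. Hence the metric error after matching is $o(w)$ everywhere.

Since $\Phi_i$ is parallel, $\partial\Phi_i=O(w^2/r)$ between the matching radii. Integrating inwards gives $|\Phi_i-\Phi_0|\le CL_i^{-1}$ there. Further inside it gives
\[|\Phi_i-\Phi_0|\le C(s_{ij}/r)^8+CL_i^{-1}\log L_i .\]
So the rescaled forms subconverge to a parallel form on $X_I$ asymptotic to $\Phi_0$. By Corollary \ref{two} it is $\Phi_\alpha$ or $\Phi_\beta$, and we choose the sign of $t_{ij}$ accordingly.

Thus $\sup|F_i^*\Phi_i-\Ph|\to0$. The metric estimate gives $\rho\nabla F_i^*\Phi_i=o(w)$, and hence $\|F_i^*\Phi_i-\Ph\|_3\to0$. The $H^4(Z)$-component of $[F_i^*\Phi_i]$ tends to $[\Phi_Z]$, and the coefficient of $e_j$ is $s_{ij}^4(1+o(1))$. The construction works equally well, with the same embeddings of $X$, if $s_{ij}$ is multiplied by a factor tending to $1$. So we can make the coefficient exactly $t_{ij}^4$.
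\end{proof}

\section{The Gluing Map}\label{glue}

\subsection{A Uniform Linear Estimate}
\begin{prop}\label{lin}
For small $t$, every closed $4$-form $\xi$ on $M_t$ with $[\xi]\in P$ and every $c\in\R$ satisfy
\[\|\xi\|+|c|\le C\|\xi^+-c\Ph\|,\]
with $C$ independent of $t$. The map $(\xi,c)\mapsto\xi^+-c\Ph$ is onto the self-dual forms of class $C^{1,1/2}$.
\end{prop}
\begin{proof}
Suppose that $t_i\to0$, $\|\xi_i\|+|c_i|=1$ and $\|\xi_i^+-c_i\Ph\|\to0$. We pass to subsequences freely.

On $Z'$ the $\xi_i$ converge in $C^1_{\rm loc}$ to a bounded closed form $\xi$ with $\xi^+=c\Phi_Z$. It is coclosed, and so extends to a harmonic form on $Z$, whose class lies in $P$. Thus $\xi$ is self-dual and orthogonal to $\Phi_Z$. Hence $\xi=0$ and $c_i\to0$. Integrating inwards with \eqref{dini}, we obtain near each $p_j$
\begin{equation}\label{tail}
\limsup_{i\to\infty}\ \sup_{\rho\ge L|t_{ij}|}|\xi_i|\le CL^{-1/2}.
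\end{equation}
On the $j$-th copy of $X$, the forms $t_{ij}^{-4}\xi_i$ converge to an exact anti-self-dual form. It decays by \eqref{tail}, and so vanishes by Lemma \ref{van}(i). Therefore $\sup|\xi_i|\to0$. Also $d{*}\xi_i=2d\xi_i^+$, so $\rho\,|d{*}\xi_i|_{0,x}=o(w)$ uniformly.

We claim that $\sup w^{-1}\rho|\nabla\xi_i|\to0$. Otherwise this quantity is bounded below at points $x_i$. By the two limits just taken, $x_i$ lies in a neck and $w(x_i)\to0$. Rescale by $\rho(x_i)$ and lift to $\R^8\setminus0$. The forms $(\xi_i-\xi_i(x_i))/w(x_i)$ converge in $C^1_{\rm loc}$ to a non-constant form $\xi'$ with
\[|\partial\xi'|\le C(r^{-1/2}+r^{-3/2}).\]
It is closed. It is also coclosed, because replacing $g_t$ by $g_0$ changes $d{*}\xi_i$ by at most $Cw(|\partial\xi_i|+|\xi_i|/\rho)=o(w/\rho)$. The components of $\partial\xi'$ are thus harmonic, extend across $0$ and decay at infinity. They vanish, which is a contradiction.

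Now apply the Schauder estimate for $d+d^*$ on each ball, subtracting the constant form $\xi_i(x)$ if the ball lies in a neck. This gives $\|\xi_i\|\to0$, a contradiction which proves the estimate.

The splitting of $H^4(M_t)$ is orthogonal and $e_j^2<0$. So $P\oplus\R[\Phi_Z]$ is a maximal positive subspace. By Hodge theory, $\xi\mapsto\xi^+$ maps the closed forms with class in this subspace isomorphically onto the self-dual forms. Our map therefore has index zero. It is injective, and hence surjective.
\end{proof}

\subsection{Proof of Theorem \ref{surj}(i)}
Choose closed representatives $\nu_h$ of $h\in H$, linear in $h$ and compactly supported in $Z'$. Put $E=\Phi_t+\nu_h-\Ph$, so that $\|E\|\le C(|h|+|t|^{3/4})$. For $(\xi,c)$ as in Proposition \ref{lin} consider the equation
\begin{equation}\label{fix}
\xi^+-c\Ph=-E^++N\bigl((E+\xi)^-+c\Ph\bigr).
\end{equation}
For small arguments, $\|N(\zeta)-N(\zeta')\|\le C(\|\zeta\|+\|\zeta'\|)\|\zeta-\zeta'\|$. By Proposition \ref{lin} and the contraction principle, there is a fixed $\ep_1>0$ such that, for small $(h,t)$, equation \eqref{fix} has exactly one solution with $\|\xi\|+|c|\le\ep_1$. It satisfies $\|\xi\|+|c|\le C\|E\|$, and it is smooth by elliptic regularity.

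By \eqref{N} the closed form
\[\Phi_{h,t}=\Phi_t+\nu_h+\xi=\Ph+E+\xi\]
is admissible. It has the stated periods. The bound on $E+\xi$ and interior estimates give $\cG(h,t)\to(Z,\Phi_Z)$.\qed

\begin{lem}\label{ahat}
$\hat A(M_t)=1$.
\end{lem}
\begin{proof}
Harmonic spinors on $\cG(0,t)$ are parallel, and $\Phi_{0,t}$ gives one positive parallel spinor. Suppose there were another unit parallel spinor orthogonal to it, of either chirality, for a sequence $t\to0$. Then there would be one on $Z$. But the lift of $G$ through $\Spin(7)$ fixes only a line in $S^+$ and nothing in $S^-=\R^8$.
\end{proof}

\section{Proof of Theorem \ref{surj}(ii)}\label{onto}

We shall move the form given by Theorem \ref{structure}(II) by a diffeomorphism until it solves \eqref{fix}. For vector fields put $\|V\|_*=\sup|V|/\rho+\|\nabla V\|$.

\begin{lem}\label{gauge}
For small $t$, the operator $T(V,c)=\pi_{1+7}(\cL_V\Phi_t)-c\Ph$ is invertible, and $\|V\|_*+|c|\le C\|T(V,c)\|$.
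\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{korn}
\|V\|_*\le C\|\cL_Vg_t\| .
\end{equation}
Suppose that $t_i\to0$, $\|V_i\|_*=1$ and $\|\cL_{V_i}g_{t_i}\|\to0$. On $Z'$ a subsequence converges to a Killing field with $|V|\le Cr$ and bounded gradient. It is parallel by Bochner's formula, and so is zero. By \eqref{dini}, the bound \eqref{tail} holds for $|\nabla V_i|$. It then holds for $|V_i|/\rho$ as well, because the lifts of $V_i$ are odd on the necks.

By Lemma \ref{van}(ii), the rescaled limits on the copies of $X$ vanish too. Hence $\sup(|V_i|/\rho+|\nabla V_i|)\to0$. Now $\nabla^2V$ is a linear expression in $\nabla\cL_Vg_t$ and $\Rm*V$, and $\rho^2\Rm=O(w)$. So $\|V_i\|_*\to0$, a contradiction. This proves \eqref{korn}.

The form $\xi=\cL_V\Phi_t$ is exact, and $\|\xi-\nabla V\diamond\Ph\|\le C|t|^{3/4}\|V\|_*$. In particular $\pi_{27}\xi$ obeys the same bound. By \eqref{korn} and Proposition \ref{lin},
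\[\|V\|_*+|c|\le C\|T(V,c)\|+C|t|^{3/4}\|V\|_* ,\]
and the last term can be absorbed. By \eqref{dirac}, the symbol of $T(\cdot,0)$ is close to that of the Dirac operator on $S^-$. So $T$ has index $1-\hat A(M_t)=0$, and is invertible.
\end{proof}

Now take $(h,t)=(h_i,t_i)$ and $\Phi'=F_i^*\Phi_i$ from Theorem \ref{structure}(II). Choose an auxiliary metric which is Euclidean on the necks and has bounded geometry at scale $\rho$. Using its exponential map, put $\phi_V(x)=\exp_xV(x)$ and
\[\mathcal F(V,c)=\pi_{1+7}(\phi_V^*\Phi'-\Ph)-c\Ph .\]
On the necks $\phi_V^*\Phi'=(1+\partial V)^*\bigl(\Phi'(x+V)\bigr)$, and near the remaining pieces $w$ is comparable to $1$. It follows that, for small $\|V\|_*$, the map $\mathcal F$ is continuously differentiable, with
\[\|d\mathcal F_{(V,c)}-T\|\le C\bigl(\|V\|_*+\|\Phi'-\Phi_t\|_3\bigr).\]
Also $\|\mathcal F(0,0)\|\to0$ as $i\to\infty$. By Lemma \ref{gauge} and the contraction principle, for large $i$ there is a zero $(V,c)$ of $\mathcal F$, with $\|V\|_*+|c|\to0$.

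The map $\phi_V$ is a diffeomorphism homotopic to the identity. So
\[\xi=\phi_V^*\Phi'-\Phi_t-\nu_h\]
is closed, has class in $P$, and satisfies $\|\xi\|\to0$. The form $\Ph+E+\xi$ is admissible, and $\pi_{1+7}(E+\xi)=c\Ph$. By \eqref{N} this says that $(\xi,c)$ solves \eqref{fix}. Uniqueness gives $\phi_V^*\Phi'=\Phi_{h,t}$. Finally, $\phi_V$ is smooth because it is an isometry between smooth metrics.

We have shown that every subsequence of $(M_i,\Phi_i)$ has a further subsequence for which Theorem \ref{surj}(ii) holds. It therefore holds for the whole sequence.\qed

\section{Proof of Theorem \ref{ein}}\label{last}

Again we may pass to subsequences. Apply Theorem \ref{structure}(I), and define $\rho$ using the scales $s_{ij}$. Compute $\hat A(M_i)$ by Chern--Weil theory, with a metric which is flat on the necks. By Lemma \ref{alg}(iii) the three $X_I$ contribute equally. So $\hat A(M_i)=1$ by Lemma \ref{ahat}.

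There is therefore a positive spinor $\psi_i$ with $D\psi_i=0$, normalized so that $|\psi_i|^2$ has mean $1$. In this section $\|\cdot\|$ is the $L^2$ norm. The Lichnerowicz formula gives
\begin{equation}\label{lich}
\|\nabla\psi_i\|^2=-2\Lambda_i\|\psi_i\|^2 .
\end{equation}
So $\Lambda_i\le0$ and $\|\nabla\psi_i\|\to0$. The Poincar\'e inequality holds uniformly, by the Ricci and diameter bounds, so $|\psi_i|\to1$ in $L^2$. We may assume that the induced spin structures on $Z'$ agree. Then $\psi_i$ converges smoothly on $Z'$ to a unit parallel spinor $\psi$.

\begin{lem}
For large $i$ we have $\Lambda_i=0$.
\end{lem}
\begin{proof}
Suppose that $\Lambda_i<0$. Put $\theta_i=\lambda_i\nabla\psi_i$, with $\lambda_i>0$ chosen so that $\|\theta_i/\rho\|=1$. We first find a non-zero limit of the $\theta_i$, and then show that no such limit exists.

\emph{First step.} Let $\mathcal D$ be the Dirac operator on $T^*\otimes S^+$. Commuting derivatives and using $D\psi_i=0$ gives $(\mathcal D\nabla\psi_i)(v)=\pm\frac12\Ric(v)\cdot\psi_i$. With \eqref{lich} this yields
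\[\|\mathcal D\theta_i\|\le C|\Lambda_i|^{1/2}\|\theta_i\|\to0 .\]
By the Weitzenb\"ock formula,
\[\|\nabla\theta_i\|^2\le o(1)+C\int|\Rm||\theta_i|^2\le C .\]
Let $K_L$ be the complement of the regions $\{Ls_{ij}<r<1/L\}$. Hardy's inequality on those regions gives
\[1\le C\|\nabla\theta_i\|^2+C\int_{K_L}\rho^{-2}|\theta_i|^2,\]
with $C$ independent of large $L$. Outside $K_L$ the function $\rho^2|\Rm|$ is as small as we wish. So for a fixed large $L$, the integral over $K_L$ is bounded below.

By Rellich's theorem we obtain a non-zero limit $\theta$, either on $Z'$ or, after rescaling, on $X$. It satisfies $\mathcal D\theta=0$ and $\theta/\rho\in L^2$.

\emph{Second step.} Both limit spaces have a parallel positive spinor, $X$ by Lemma \ref{par}. It identifies $T^*\otimes S^+$ with $\Lambda^1\oplus\Lambda^1\oplus\Lambda^3_{48}$, and $\mathcal D^2$ with the Hodge Laplacian \cite{Wa}. On $X$, interior estimates show that $\theta$ decays. So $\theta=0$ by Lemma \ref{van}(i), and the non-zero limit must be on $Z'$.

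Since $\theta/\rho\in L^2$, the equation extends across the points $p_j$. Harmonic 1-forms on $Z$ are parallel, and they vanish because $G$ fixes no vector. Hence $\theta$ corresponds to a non-zero harmonic form $\gamma\in\Omega^3_{48}(Z)$.

Let $\Psi_i$ be the 4-form given by the square of $\psi_i$. Then $d\Psi_i=B(\psi_i,\nabla\psi_i)$ for a universal bilinear map $B$. The map $B(\psi,\cdot)$ is $\Spin(7)$-equivariant. It is non-zero on the 48-dimensional summand, since the differential of an admissible form determines its torsion \cite{Fe}. Thus
\[d(\lambda_i\Psi_i)\to B(\psi,\theta)=c\,{*}\gamma,\qquad c\ne0,\]
in $L^2_{\rm loc}(Z')$. So $*\gamma$ has zero class in $H^5(Z')=H^5(Z)$. Being harmonic it vanishes, which is a contradiction.
\end{proof}

By \eqref{lich} the spinor $\psi_i$ is now parallel. It defines a torsion-free structure $\Phi_i$ inducing $g_i$. These converge to the parallel form $\Phi'$ defined by $\psi$, which extends over the points $p_j$.

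The spin structure on the $j$-th neck extends over $X$, which is not flat. By Lemmas \ref{par} and \ref{alg}, its invariant positive spinors therefore form an axis. Hence $\psi(p_j)$ spans an axis, and an isometry of $\cC$ carries $\Phi'(p_j)$ to $\Phi_0$. So $(Z,\Phi')$ is a Joyce orbifold. Any such form is determined by its axis at $p_1$, so there are at most three. This proves Theorem \ref{ein}, and with it Theorem \ref{main}.\qed

\begin{thebibliography}{99}
\bibitem{An} M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).
\bibitem{Ba} S. Bando, Bubbling out of Einstein manifolds, Tohoku Math. J. 42 (1990).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem{Ca} E. Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
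\bibitem{CGH} D. Calderbank, P. Gauduchon and M. Herzlich, Refined Kato inequalities and conformal weights in Riemannian geometry, J. Funct. Anal. 173 (2000).
\bibitem{CC} J. Cheeger and T. H. Colding, On the structure of spaces with Ricci curvature bounded below I, II, J. Differential Geom. 46 (1997) and 54 (2000).
\bibitem{CN} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).
\bibitem{Cl} R. Clancy, New examples of compact manifolds with holonomy Spin(7), Ann. Global Anal. Geom. 40 (2011).
\bibitem{DWW} X. Dai, X. Wang and G. Wei, On the stability of Riemannian manifold with parallel spinors, Invent. Math. 161 (2005).
\bibitem{Fe} M. Fern\'andez, A classification of Riemannian manifolds with structure group Spin(7), Ann. Mat. Pura Appl. 143 (1986).
\bibitem{FHN} L. Foscolo, M. Haskins and J. Nordstr\"om, Complete noncompact $G_2$-manifolds with ALC asymptotics, arXiv:2604.14704.
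\bibitem{Im} Y. Imagi, Surjectivity of a gluing construction in special Lagrangian geometry, arXiv preprint (2011).
\bibitem{JN} W. Jiang and A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, Ann. of Math. 193 (2021).
\bibitem{J1} D. Joyce, A new construction of compact 8-manifolds with holonomy Spin(7), J. Differential Geom. 53 (1999), arXiv:math/9910002.
\bibitem{J2} D. Joyce, Compact Manifolds with Special Holonomy, Oxford University Press, 2000.
\bibitem{KL} S. Karigiannis and J. Lotay, Deformation theory of $G_2$ conifolds, arXiv:1212.6457.
\bibitem{Kr} P. B. Kronheimer, A Torelli-type theorem for gravitational instantons, J. Differential Geom. 29 (1989).
\bibitem{Le} F. Lehmann, Deformations of asymptotically conical Spin(7)-manifolds, Comm. Anal. Geom. 32 (2024), arXiv:2101.10310.
\bibitem{Na} H. Nakajima, Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem, Adv. Stud. Pure Math. 18-I (1990).
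\bibitem{No} J. Nordstr\"om, Ricci-flat deformations of metrics with exceptional holonomy, Bull. London Math. Soc. 45 (2013).
\bibitem{Oz} T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds I, II, arXiv:1909.12957 and arXiv:1909.12960.
\bibitem{Ta} S. Tachibana, A theorem on Riemannian manifolds of positive curvature operator, Proc. Japan Acad. 50 (1974).
\bibitem{Wa} M. Y. Wang, Preserving parallel spinors under metric deformations, Indiana Univ. Math. J. 40 (1991).
\bibitem{Wi} E. Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981).
\bibitem{Ya} Y. Yao, Resolution of compact Einstein orbifolds in general dimensions, arXiv:2603.14929.
\end{thebibliography}
\end{document}
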